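# Greenberg's exceptional zero formula for self-dual representations of GL(2n+1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the leading term formula in Greenberg's exceptional zero conjecture for self-dual ordinary cuspidal representations of $\mathrm{GL}_{2n+1}$ over totally real fields, for any number of exceptional primes. We assume that the Galois representation is irreducible and, as the definition of the $\mathcal L$-invariant requires, that its Bloch–Kato Selmer group vanishes. Both conditions hold for all even symmetric powers of non-CM Hilbert modular forms. The proof expresses the leading term as a $p$-adic limit of averages of Gross regulators, and evaluates this limit on a definite orthogonal group.

## 1. Introduction

### 1.1. Results

Fix an odd prime $p$ and an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$. Let $F$ be totally real of degree $d$. Let $\Pi$ be a self-dual, regular algebraic, cuspidal representation of $\mathrm{GL}_{2n+1}(\mathbb A_F)$, $n\ge1$, with central character $\eta$.

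Let $V$ be the Galois representation with $L(s,V)=L(s,\Pi)$. Its coefficient field $E/\mathbb Q_p$ is finite and will be enlarged when convenient. It is orthogonal, of determinant $\eta$. Its Hodge–Tate weights at an embedding $\sigma$ are $0$ and $\pm k_{\sigma,i}$, with $k_{\sigma,1}>\dots>k_{\sigma,n}>0$; the cyclotomic character has weight $1$. We assume:

- **(Crit)** $s=0$ is critical, that is, $\eta_v(-1)=(-1)^{n+1}$ for $v\mid\infty$.
- **(Pan)** For each $\mathfrak p\mid p$, $V|_{G_{\mathfrak p}}$ has an $n$-dimensional subrepresentation $V^+_{\mathfrak p}$ with positive Hodge–Tate weights. This holds if $\Pi$ is ordinary.
- **(Irr)** $V$ is absolutely irreducible.

There is no restriction on ramification. The space $V^+_{\mathfrak p}$ is isotropic, and $V^0_{\mathfrak p}=(V_{\mathfrak p}^+)^\perp/V_{\mathfrak p}^+\simeq\eta_{\mathfrak p}$. Put
$$R=\{\mathfrak p\mid p:\eta_{\mathfrak p}=1\},\qquad r=\#R.$$

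Let $\Gamma\subset1+p\mathbb Z_p$ be the Galois group of the cyclotomic $\mathbb Z_p$-extension of $F$. We view a finite order character $\chi$ of $\Gamma$ as the Hecke character $v\mapsto\chi(\langle \mathrm Nv\rangle)$. Let $\Lambda$ be the ring of bounded measures on $\Gamma$, with values in a sufficiently large finite extension of $\widehat{\mathbb Q_p^{\rm ur}}$. Let $\Lambda_0$ be its localization at the trivial character.

Write $L^p$ for a finite $L$-function without its factors above $p$, and $\gamma_p$ for the product of the local $\gamma$-factors above $p$, for the standard additive character $\psi$. Let $D_{\mathfrak p}$ be the Weil–Deligne representation of $V_{\mathfrak p}^+$. Define
$$L^{\rm mod}(s,\chi)=\gamma_p(s,D\otimes\chi)^{-1}\frac{L^p(s,\Pi\otimes\chi)}{L(0,\Pi)},\qquad 
\mathcal E^+=\lim_{s\to0}\frac{L^{\rm mod}(s,1)}{\prod_{\mathfrak p\in R}(1-\mathrm N\mathfrak p^{-s})}.$$
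This is the Coates–Perrin-Riou modification. We use as period the value $L(0,\Pi)$, which is nonzero by Jacquet–Shalika and (Crit). We shall see that $\mathcal E^+$ is finite and nonzero.

For $\mathfrak p\in R$, identify $V^0_{\mathfrak p}$ with $E$ by a vector of norm $1$. Then $H^1(F_{\mathfrak p},V^0_{\mathfrak p})=\mathrm{Hom}(F_{\mathfrak p}^\times,E)$ contains the valuation $o_{\mathfrak p}$ and $\ell_{\mathfrak p}=\log_p\circ\,\mathrm N_{F_{\mathfrak p}/\mathbb Q_p}$. Let $\mathrm{Sel}\subset H^1(F,V)$ consist of the classes $c$ such that:

- at every $\mathfrak p\mid p$, $c$ lies in the subspace $H^1(F_{\mathfrak p},(V^+_{\mathfrak p})^\perp)$;
- its image $c^0_{\mathfrak p}\in H^1(F_{\mathfrak p},V^0_{\mathfrak p})$ lies in $E\ell_{\mathfrak p}+Eo_{\mathfrak p}$ if $\mathfrak p\in R$, and is zero otherwise.

Call an $R\times R$ matrix $\mathsf L$ *admissible* if for each $j\in E^R$ there is $c\in\mathrm{Sel}$ with
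$$c^0_{\mathfrak p}=j_{\mathfrak p}\ell_{\mathfrak p}+(\mathsf Lj)_{\mathfrak p}\,o_{\mathfrak p}\qquad(\mathfrak p\in R).$$
A class in $\mathrm{Sel}$ with all $c^0_{\mathfrak p}$ unramified is de Rham, so by purity it lies in $H^1_f(F,V)$. Thus if $H^1_f(F,V)=0$ there is at most one admissible matrix. One exists, as our proof will also show. Its determinant is Greenberg's invariant $\mathcal L(V)$ [Gr], with the sign convention of [DKV].

**Theorem A.** *Assume (Crit), (Pan) and (Irr).*

1. *There is a unique $\mathbf L\in\Lambda_0$ with $\mathbf L(\chi)=L^{\rm mod}(0,\chi)$ for all but finitely many finite order $\chi$.*
2. *The function $L_p(\Pi,s)=\mathbf L(x\mapsto x^{-s})$ vanishes to order at least $r$ at $s=0$.*
3. *If $H^1_f(F,V)=0$, then*
$$L_p(\Pi,s)=\mathcal L(V)\,\mathcal E^+\,s^r+O(s^{r+1}).$$

With another period $\Omega$, both sides are multiplied by $L(0,\Pi)/\Omega$. By uniqueness, the theorem applies to any construction of the $p$-adic $L$-function.

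**Corollary B.** *Let $\rho$ be the Galois representation of a non-CM cuspidal Hilbert eigenform of regular algebraic weight, nearly ordinary at all primes above $p$. Let $n\geq1$, and let $\eta^2=1$ satisfy (Crit). Then all three conclusions of Theorem A hold for*
$$V=\mathrm{Sym}^{2n}\rho\otimes(\det\rho)^{-n}\otimes\eta .$$
*Suppose further that $\rho$ comes from an elliptic curve which, at each $\mathfrak p\in R$, has multiplicative reduction and $F_{\mathfrak p}=\mathbb Q_p$. Then the order of vanishing is exactly $r$.*

For example, take a non-CM elliptic curve over $\mathbb Q$ with good ordinary reduction at $p$. Let $\alpha$ be the unit root of Frobenius and $\beta=p/\alpha$. The symmetric powers with a trivial zero are the $\mathrm{Sym}^{2n}$ with $n$ odd, and for all of them
$$L_p'(\Pi,0)=\mathcal L(V)\prod_{i=1}^n\bigl(1-(\beta/\alpha)^i\bigr)\bigl(1-p^{-1}(\beta/\alpha)^i\bigr).$$

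Greenberg also conjectures that $\mathcal L(V)\neq0$. We do not prove this in general.

### 1.2. Previous work

Benois [Be] extended Greenberg's conjecture to non-ordinary and non-critical situations. He proved its analogue, up to units, for Perrin-Riou's algebraic $p$-adic $L$-functions. For analytic $p$-adic $L$-functions, the closest results are the following.

- For characters of totally real fields, the formula is the Gross–Stark conjecture, proved by Dasgupta, Kakde and Ventullo [DKV]. For central values on $\mathrm{GL}_2$, see [GS, Sp, BDJ].
- For symmetric powers of CM forms it reduces to the abelian case [Gr, Ha].
- For the symmetric square of an ordinary form over $\mathbb Q$ it is due to Dasgupta [Da]. His proof uses Beilinson–Flach elements.
- For zeros of Steinberg type, Rosso [Ro], following Greenberg–Tilouine, treats symmetric squares of certain weight two Hilbert forms with one prime above $p$, and some base changes. Liu–Rosso [LR] treat Siegel forms over $\mathbb Q$. Barrera Salazar–Graham–Williams [BGW] treat $\mathrm{GL}_3/\mathbb Q$.

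To my knowledge, no crystalline case of Theorem A(3) with $n\ge2$ was known, even over $\mathbb Q$. The case $n=1$ over a general totally real field is also new.

### 1.3. Method

We construct $\mathbf L$ by the doubling method, following [BS, LR]. Each Fourier coefficient of the Eisenstein measure contains the Deligne–Ribet function of a CM extension of $F$ in which all primes of $R$ split. By [DKV], the leading term is therefore a limit of weighted averages of Gross regulators (§3).

The Siegel–Weil formula turns these CM fields into torus orbits on a definite $\mathrm{SO}(2n+2)$ (§4). We construct one continuous function $\mathcal D$ whose mean on each such orbit is its Gross regulator (§7). On ordinary forms, $\mathcal D$ acts as a Jacobian of Hecke eigenvalues, which equals $\mathcal L(V)$ (§§5–6).

Cup products appear in the theory of automorphic $\mathcal L$-invariants in [Sp, GR], and Jacobians in [Hi]. The argument of §6 is a form of Ribet's method.

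## 2. Three results used

**(G) Galois representations** ([BLGGT, Thm. 2.1.1], [Ca]). A regular algebraic, essentially self-dual cuspidal representation of $\mathrm{GL}_N(\mathbb A_F)$ is essentially tempered. It has a de Rham Galois representation, with the expected weights and with local–global compatibility at all finite places. The Galois representation is orthogonal when its multiplier is totally even.

**(A) Endoscopic classification** ([Ar, Thm. 1.5.2], [Ta]). Every member of the global packet of $\mathrm{Sp}_{2n}$ with parameter $\Pi\otimes\eta$ occurs in the discrete spectrum. Being tempered at infinity, it is cuspidal.

Let $H$ be a totally definite $\mathrm{SO}(2n+2)$, quasi-split at all finite places. Each automorphic representation of $H$ has a parameter $\boxplus\,\Pi_i[d_i]$, with matching Satake parameters and infinitesimal character. If the parameter is tempered, the local components lie in the corresponding $L$-packets. Representations with parameter $\Pi\boxplus1$ have multiplicity one.

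Semisimplified local parameters are compatible with parabolic induction ([Mœ]; see also [Pe, Prop. 2.4.3]). The results left unproved in [Ar] are supplied by the preprints [AGIKMS, HD].

**(GS) Gross–Stark** ([DR], [DKV]). Let $\xi$ be a totally odd quadratic character of $F$, trivial at exactly the primes $R$ among those above $p$. There is $\mu_\xi\in\Lambda_0$ with $\mu_\xi(\chi)=L^p(0,\xi\chi)$. For a generator $x_0$ of $\Gamma$, the measure $(x_0[x_0]-1)\mu_\xi$ is integral. Moreover,
$$\mu_\xi(x^{-s})=\mathcal R(\xi)\cdot\lim_{s'\to0}\frac{L^p(s',\xi)}{\prod_{\mathfrak p\in R}(1-\mathrm N\mathfrak p^{-s'})}\cdot s^r+O(s^{r+1}).$$
Here $\mathcal R(\xi)=\det(-\ell_{\mathfrak p}(u_j))/\det(o_{\mathfrak p}(u_j))$, where $u_1,\dots,u_r$ are independent norm one $R$-units in the CM field of $\xi$.

Until §8.2 we assume
$$\eta\ne1\quad\text{or}\quad d\text{ is even}.\tag{$*$}$$

## 3. The leading term as an average of Gross regulators

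The letter $C$ denotes nonzero constants independent of the variables $m,T,\chi$ below.

### 3.1. Notation

By $(*)$ and the product formula for Hasse invariants, there is a totally positive quadratic space $\mathbb V/F$, of dimension $2n+2$ and character $\eta$, such that $H=\mathrm{SO}(\mathbb V)$ is quasi-split at every finite place. For a tuple $x$ of vectors put $Q(x)=\frac12((x_i,x_j))$.

Write $\mathbb V\otimes\mathbb Q_p=X\oplus\mathbb V_0\oplus Y$, with $X,Y$ isotropic of rank $n$ and equipped with dual bases. The stabilizer of $X$ is $MN$, where
$$M=\mathrm{GL}_n(F_p)\times A,\qquad A=\mathrm{SO}(\mathbb V_0)=\prod_{\mathfrak p}A_{\mathfrak p}.$$
We identify $A_{\mathfrak p}=F_{\mathfrak p}^\times$ for $\mathfrak p\in R$; the other $A_{\mathfrak p}$ are compact. Let $z\in M$ act by $p,1,p^{-1}$ on $X,\mathbb V_0,Y$.

Put $\lambda_{\sigma,i}=k_{\sigma,i}-(n+1-i)$ and $|\lambda|=\sum_{\sigma,i}\lambda_{\sigma,i}$. Let $U$ be the algebraic representation of $\mathrm{Res}_{F/\mathbb Q}H$ with highest weights $(\lambda_\sigma,0)$, and $\langle\ ,\ \rangle$ its invariant form.

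Let $G=\mathrm{Sp}_{2n}$ and let $\iota:G\times G\to\mathrm{Sp}_{4n}$ be the block embedding. In both groups write $\mathbf m(a)=\mathrm{diag}(a,{}^ta^{-1})$ and $\mathbf n(b)$ for the usual elements of the Siegel parabolic, and $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Put $\xi=\eta\chi^{-1}$. We use sections on $\mathrm{Sp}_{4n}$ satisfying
$$\Phi(\mathbf m(a)\mathbf n(b)g)=\xi(\det a)|\det a|^{s+n+1/2}\Phi(g).$$
For $\chi=1$ and $s=\frac12$, a Schwartz function $\varphi$ on $\mathbb V^{2n}$ gives the Siegel–Weil section $\omega(g)\varphi(0)$.

Let $w_0=w\,\mathbf n\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Its class modulo the Siegel parabolic has stabilizer $\{(g,g^*)\}$ in $G\times G$, and $\mathbf m(a)^*=\mathbf m({}^ta^{-1})$. Let $\pi$ be cuspidal with parameter $\Pi\otimes\eta$. For $u_1\in\pi$ and $u_2$ with $u_2(g^*)\in\bar\pi$, put $[u_1,u_2]=\int u_1(g)u_2(g^*)\,dg$. Fix a large finite set $S$ of places. The doubling identity [GPR] is
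$$\iint\mathbf E(\iota(g_1,g_2),\Phi)\,u_1(g_1)u_2(g_2)=L^S(s+\tfrac12,\Pi\otimes\chi^{-1})\prod_{v\in S}Z_v,\tag{3.1}$$
where $Z_v=\int\Phi_v(w_0\iota(g,1))[gu_{1,v},u_{2,v}]\,dg$. Here $\mathbf E$ is the Siegel Eisenstein series multiplied by $L^S(s+n+\frac12,\xi)\prod_{j=1}^nL^S(2s+2j-1,\xi^2)$. Since $\pi$ is tempered, the $Z_v$ converge at $s=\frac12$.

### 3.2. Local data

By (A), we may choose each $\pi_v$, $v\in S$, freely in its packet.

**Real places.** By [KV], there is an equivariant pluriharmonic polynomial map $\mathsf h:\mathbb V_\infty^n\to U$, homogeneous of degree $|\lambda|$, such that each coordinate of
$$\varphi_\infty(x)=\mathsf h(x)e^{-2\pi\operatorname{tr}Q(x)}$$
generates the holomorphic discrete series of weight $\lambda+n+1$. Let $\pi_\infty$ be the contragredient of this discrete series.

The function $\langle\varphi_\infty(x),\varphi_\infty(y)\rangle$ is a polynomial in $Q(x,y)$ times the Gaussian. It is therefore obtained from the Gaussian by an element of the enveloping algebra. Apply that element to the standard section of scalar weight $n+1$ to obtain $\Phi_\infty$. At $s=\frac12$ this is a Siegel–Weil section, and $\Phi_\infty(w_0\iota(g,1))$ is a nonzero matrix coefficient of the discrete series. By Schur orthogonality we can choose vectors with $Z_\infty\ne0$.

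**Finite $v\in S$, $v\nmid p$.** As $H_v$ is quasi-split, some member of the packet has nonzero theta lift to $\mathrm O(\mathbb V_v)$ [AG, Thm. D.2]. By [GQT, §11], we can then choose $\pi_v$, vectors, and $\varphi_{1,v},\varphi_{2,v}\in\mathcal S(\mathbb V_v^n)$ such that $Z_v\ne0$ for the Siegel–Weil section of $\varphi_{1,v}\otimes\varphi_{2,v}$. Extend this section to all $(s,\chi)$ by keeping its restriction to the standard maximal compact subgroup fixed. Then $Z_v$ is a rational function of $\chi(v)$ at $s=\frac12$.

**Primes above $p$.** Normalize slopes of Frobenius so that $|\cdot|$ has slope $-1$. By weak admissibility, $D_{\mathfrak p}$ has slopes $\le-1$. The semisimplified parameter of $\Pi_{\mathfrak p}$ is $D_{\mathfrak p}\oplus\eta_{\mathfrak p}\oplus D_{\mathfrak p}^\vee$. The slopes of an indecomposable Weil–Deligne representation form a progression of difference $1$. Hence
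$$\Pi_{\mathfrak p}\otimes\eta_{\mathfrak p}=\tau_0\times\mathrm{St}_{2a+1}\times\tau_0^\vee,$$
with $a\ge0$ and $\tau_0$ tempered of negative slopes. The packet consists of the constituents of
$$\tau_0\rtimes\mathrm{St}_{\mathrm{Sp}_{2a}}\subset\bigl(\tau_0\times\mathrm{St}_a|\cdot|^{(a+1)/2}\bigr)\rtimes1.$$
By Frobenius reciprocity and duality, the normalized Jacquet module of $\pi_p$ for the opposite Siegel parabolic contains an irreducible $\tau^\vee$, where $\tau\otimes\eta$ has the same semisimplified parameter as $D$. Weak admissibility shows that
$$\alpha_0=p^{|\lambda|+dn(n+1)/2}\,\omega_\tau(p)$$
is a $p$-adic unit.

Choose $u_{1,p},u_{2,p}$ whose Jacquet images $\bar u_1\in\tau^\vee$ and $\bar u_2$ pair nontrivially. Choose $c_0\ge1$ such that $J=1+p^{c_0}M_n(\mathcal O_p)$ fixes these images and $\eta(\det J)=1$. Let $\mathfrak B$ be the lattice dual to $p^{2c_0}\mathrm{Sym}_n(\mathcal O_p)$, and put $t=\mathbf m(p)\in G(F_p)$. After translating by a negative power of $t$, we may assume that both vectors are fixed by $\mathbf n(\mathfrak B)$.

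For $m\geq0$ and $T=\left(\begin{smallmatrix}T_1&B/2\\{}^tB/2&T_2\end{smallmatrix}\right)$, put
$$\beta(B)=1_J(B)\,\xi_p(\det B),\qquad \beta_m(T)=\beta(B)\cdot1\bigl[T_1,T_2\in p^{2m+2c_0}\mathrm{Sym}_n(\mathcal O_p)\bigr].$$
Let $\Phi_p$ be supported on the big cell, with $\Phi_p(w\mathbf n(b))=\int\beta_m(T)\psi(\operatorname{tr}Tb)\,dT$. Finally set
$$\mathbf E_m(g;\chi)=p^{2m(|\lambda|+dn(n+1))}\,\mathbf E\bigl(g\,\iota(t^m,t^m),\Phi\bigr)\big|_{s=1/2},$$
$$I_m(\chi)=\iint\mathbf E_m(\iota(g_1,g_2);\chi)\,u_1(g_1)u_2(g_2),\qquad I_m=I_m(1).$$

### 3.3. Fourier coefficients

By strong approximation it suffices to take $g$ archimedean. The support of $\Phi_p$ implies that only the big cell contributes, and only indices $T$ with $\beta_m(T')\ne0$, where $T'=p^{2m}T$. These $T$ are nondegenerate. Let $\xi_T$ be $\eta$ times the character of $F(\sqrt{(-1)^n\det T})$. Then $\xi_{T,\mathfrak p}=\eta_{\mathfrak p}$ for $\mathfrak p\mid p$, and $\xi_T$ is totally odd if $T\gg0$.

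The local factors of the $T$-th coefficient are as follows [Sh].

- Outside $S$ they give $L^S(s+\frac12,\xi_T\chi^{-1})$ times integer polynomials in $\xi(v)\mathrm Nv^{-s-n-1/2}$.
- At finite $v\in S$, $v\nmid p$, the Whittaker integral reduces to a finite sum. At $s=\frac12$ it is a Laurent polynomial in $\chi(v)$, whose coefficients are $p$-adically bounded independently of $T$. It vanishes for $T$ outside a fixed lattice.
- At $p$ and $s=\frac12$ the factor is $p^{-2mdn^2}\beta_m(T')$.
- At infinity and $s=\frac12$ the factor vanishes unless $T\gg0$. In that case, for $g=\iota(g_1,g_2)$, it is
$$C\,\mathrm N(\det T)^{1/2}\langle\omega(g_1)\varphi_\infty(x),\omega(g_2)\varphi_\infty(y)\rangle,\qquad Q(x,y)=T.$$

The $L$-function has a pole only if $\chi=\xi_T=1$, and then the archimedean factor vanishes. So $\mathbf E_m$ is well defined, and for $\chi\ne1$ only $T\gg0$ contribute. For $T\gg0$ the coefficient is
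$$L^p(1,\xi_T\chi^{-1})\,\mathsf w_T(\chi)\,\beta_m(T')\,\mathrm N(\det T')^{1/2}\,p^{2m|\lambda|}\langle\omega(g_1)\varphi_\infty(x),\omega(g_2)\varphi_\infty(y)\rangle,\tag{3.2}$$
with $\mathsf w_T\in\Lambda$ bounded independently of $T$. One coefficient field suffices: apart from finitely many constants, only roots of unity of order prime to $p$ and square roots of rationals occur.

### 3.4. The Siegel–Weil formula

Choose an integral lattice $\mathfrak L_0\subset\mathbb V_0$. Let $\varphi_{1,p}$ be the characteristic function of
$$x_X\in J,\qquad x_0\in p^{c_0}\mathfrak L_0^n,\qquad x_Y\in p^{2c_0}M_n(\mathcal O_p).$$
Define $\varphi_{2,p}$ by exchanging $X$ and $Y$. With the unramified functions outside $S$, we obtain $U$-valued functions $\varphi_i=\varphi_\infty\otimes\varphi_{i,f}$. Put
$$\varphi_p^{(m)}(x,y)=\varphi_{1,p}(p^{-m}z^mx)\,\varphi_{2,p}(p^{-m}z^{-m}y).$$

Choose $K^pK_p\subset H(\mathbb A_f)$ fixing both $\varphi_i$. Take $K^p$ neat and hyperspecial outside $S$, and $K_p=\bar N_0M_0N_0$ a deep principal congruence subgroup. Put
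$$\Omega=H(F)\backslash H(\mathbb A_f)/K^p,\qquad K_m=z^mK_pz^{-m}\cap z^{-m}K_pz^m.$$
The space $\Omega$ is profinite, and every compact subgroup of $H(F_p)$ acts freely on it.

The pushforward of $\varphi_p^{(m)}dx\,dy$ by $Q$ is a constant multiple of $\beta_m\,dT$, for $\chi=1$. To see this, use ${}^tx_Xx_Y$ and ${}^ty_Yy_X$ as coordinates in place of $x_Y,y_X$. Their symmetric parts make $T_1,T_2$ uniformly distributed. With all other coordinates fixed, $y_Y\mapsto B$ is an isometry of $J$. Comparing volumes, the multiple is $Cp^{-2mdn(n+1)}=C\operatorname{vol}(K_m)$.

Thus for $\chi=1$ and $s=\frac12$, the section $\Phi_p$ is the Siegel–Weil section of $C\operatorname{vol}(K_m)^{-1}\varphi^{(m)}_p$. By §3.3, the nondegenerate Fourier coefficients depend on the finite sections only through their values at $s=\frac12$. By the anisotropic Siegel–Weil formula [KR], they are those of the theta integral. We may integrate over $\mathrm{SO}(\mathbb V)$ because $\dim\mathbb V>2n$. The degenerate coefficients vanish on both sides. Applying $\omega(\iota(t^m,t^m))$ gives
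$$\mathbf E_m(\iota(g_1,g_2);1)=Cp^{2m|\lambda|}\sum_{h\in\Omega/K_m}\bigl\langle\theta(g_1,hz^{-m};\varphi_1),\theta(g_2,hz^m;\varphi_2)\bigr\rangle.\tag{3.3}$$
The $T$-th coefficient corresponds to the terms with $Q(x,y)=T$. In particular only $T\gg0$ contribute for $\chi=1$ as well.

### 3.5. Two expressions for $I_m(\chi)$

**Lemma 3.1.** *For $m$ large in terms of $\chi$, the restriction of $\mathbf E_m(\cdot;\chi)$ to $G\times G$ has a level independent of $m$ and $\chi$.*

*Proof.* Write $b=\left(\begin{smallmatrix}b_1&x\\{}^tx&b_2\end{smallmatrix}\right)$. On the big cell, the translate of $\Phi_p$ by $\iota(t^m,t^m)$ is a multiple of $1_{\mathfrak B}(b_1)1_{\mathfrak B}(b_2)\hat\beta(p^{-2m}x)$. For large $m$, the matrix $x$ is integral on its support. Since
$$\hat\beta(k^{-1}x)=\xi(\det k)\hat\beta(x)\qquad(k\in J),$$
this section is fixed by $\mathbf n(\mathfrak B)$ and $\mathbf m(J)$ in the first factor.

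Consider a lower unipotent element with entry $y$, and put $k=1+b_1y$. It sends $(b_1,x,b_2)$ to $(k^{-1}b_1,\ k^{-1}x,\ b_2-{}^tx\,yk^{-1}x)$. For $y$ in a fixed small lattice we have $k\in J$, and the automorphy factor is $\xi(\det k)^{-1}$. So the section is fixed. The second factor is symmetric. ∎

These restrictions, and the theta series in (3.3), therefore lie in fixed finite-dimensional spaces of holomorphic forms. On such a space, integration against $u_i$ is a finite linear combination of Fourier coefficients at archimedean points. Fix these combinations.

For fixed $g_1$ and $T_1$, the Iwasawa decomposition shows that $\omega(g_1)\varphi_\infty$ agrees on $\{Q(x)=T_1\}$ with an equivariant polynomial map of degree $|\lambda|$. So the last two factors of (3.2) together are one of finitely many polynomials in the $p$-integral matrix $T'$. We obtain a finite sum
$$I_m(\chi)=\sum_{T\gg0}L^p(1,\xi_T\chi^{-1})\,\mathsf w_{m,T}(\chi)\qquad(m\gg_\chi0),\tag{3.4}$$
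with $\mathsf w_{m,T}\in\Lambda$ uniformly bounded. Put
$$a_m(T)=L^p(1,\xi_T)\mathsf w_{m,T}(1),\qquad I_m^\flat=\sum_T\mathcal R(\xi_T)\,a_m(T).$$

**Lemma 3.2.** *For $m\gg_\chi0$,*
$$I_m(\chi)=\alpha_0^{2m}\,Z(\chi)\,\gamma_p(1,D\otimes\chi^{-1})^{-1}L^p(1,\Pi\otimes\chi^{-1}),$$
*where $Z$ is independent of $m$ and defines a unit of $\Lambda_0$. In particular, $\alpha_0^{-2m}I_m$ is eventually a nonzero constant.*

*Proof.* By (3.1) and our choices, only the integral at $p$ remains. A dense open subset of the doubling orbit is represented by $(\mathbf m(x^{-1})\mathbf n(b_1),\mathbf n(b_2))$, with invariant measure $|\det x|^{-n-1}d^\times x\,db_1db_2$. There the section equals $\xi(\det x)|\det x|^{s+n+1/2}\Phi_p(w\mathbf n(b))$. Move $\iota(t^m,t^m)$ onto the vectors and integrate over $b_1,b_2$. The result is
$$C\int_{\mathrm{GL}_n(F_p)}\hat\beta(x)\,\xi(\det x)|\det x|^{s-1/2}\,[\mathbf m(p^{2m}x)^{-1}u_1,u_2]\,d^\times x.$$
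The support of $\hat\beta$ is bounded. For large $m$, Casselman's asymptotic formula [Cas, §4] therefore makes the bracket equal to
$$\bigl(p^{-dn(n+1)/2}\omega_\tau(p)\bigr)^{2m}|\det x|^{(n+1)/2}\,[\tau^\vee(x^{-1})\bar u_1,\bar u_2].$$
The last factor is a matrix coefficient of $\tau$, constant and nonzero on $J$. We have a Godement–Jacquet integral for $\tau\otimes\xi$ at $s+\frac12$. By its functional equation [GJ], it equals $C\gamma_p(s+\frac12,\tau\otimes\xi)^{-1}$.

This proves the formula. The factor $\gamma_p(1,D\otimes\chi^{-1})$ is finite and nonzero because $D$ has negative slopes. ∎

**Proposition 3.3.** *Theorem A(1) holds, $\mathcal E^+$ is finite and nonzero, and*
$$L_p(\Pi,s)=\Bigl(\lim_{m\to\infty}I_m^\flat/I_m\Bigr)\,\mathcal E^+s^r+O(s^{r+1}).$$

*Proof.* The global functional equations give
$$\gamma_p(1-s,\eta\chi^{-1})^{-1}L^p(1-s,\xi_T\chi^{-1})=\kappa_T(s)\chi(\mathfrak a_T)L^p(s,\xi_T\chi),\tag{3.5}$$
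$$\gamma_p(1-s,\eta\chi^{-1})^{-1}\frac{L^p(1-s,\Pi\otimes\chi^{-1})}{\gamma_p(1-s,D\otimes\chi^{-1})}=\kappa(s)\chi(\mathfrak a)L^{\rm mod}(s,\chi).\tag{3.6}$$
Here $\mathfrak a_T,\mathfrak a$ are fractional ideals prime to $p$. By criticality, $\kappa_T$ and $\kappa$ are regular and nonzero at $0$. The number $\kappa_T(0)$ is a fixed constant times an epsilon factor away from $p\infty$, which is a $p$-adic unit. Define
$$\mu_m=\alpha_0^{-2m}\sum_T\kappa_T(0)\,[\mathfrak a_T]\,\mathsf w_{m,T}\,\mu_{\xi_T}.$$
After multiplication by $x_0[x_0]-1$, these are uniformly bounded measures. By (3.4)–(3.6) and Lemma 3.2, for each $\chi$ and all large $m$,
$$\mu_m(\chi)=\kappa(0)\chi(\mathfrak a)Z(\chi)L^{\rm mod}(0,\chi).$$
A bounded sequence of measures that is eventually constant on each finite order character converges weakly, and so do its moments. Let $\mu=\lim\mu_m$. Then $\mathbf L=\mu/(\kappa(0)[\mathfrak a]Z)$ has the required values. It is unique by Weierstrass preparation.

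Put $g_0=\lim_{s\to0}\gamma_p(1-s,\eta)^{-1}/\prod_R(1-\mathrm N\mathfrak p^{-s})$, which is finite and nonzero. By (GS) and (3.5),
$$\mu_m(x^{-s})=g_0\alpha_0^{-2m}I^\flat_m\,s^r+O(s^{r+1}).$$
By (3.6) and Lemma 3.2, $g_0\alpha_0^{-2m}I_m=\kappa(0)Z(1)\mathcal E^+$ for large $m$. Divide and pass to the limit. ∎

For $r=0$ we have $I_m^\flat=I_m$, and Theorem A follows under $(*)$. In §§4–7 we assume $r>0$.

## 4. Weighted sums on the orthogonal group

Let $H(F_p)$ act on continuous functions $\Omega\to U$ by $(gf)(h)=g\,f(hg)$. Put
$$\Theta_i(h)=\int\theta(g,h;\varphi_i)u_i(g)\,dg,\qquad f_i(h)=h_p^{-1}\Theta_i(h).$$
The $f_i$ are $K_p$-invariant functions on $\Omega$. Let $\mathbb T$ be the algebra of spherical Hecke operators outside $S$ that are invariant under the local outer automorphisms. By [Ra], the $f_i$ are $\mathbb T$-eigenforms with the Satake parameters of $\Pi\boxplus1$.

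Write $N_k=z^kN_0z^{-k}$. On $N_0$-invariant functions define $\mathbf U=p^{|\lambda|}\sum_{\nu\in N_0/N_1}\nu z$. On $K_p$-invariant functions define $(f,f')=\sum_{\Omega/K_p}\langle f,f'\rangle$.

For a locally constant $N_0M_0$-invariant function $\mathcal D':\Omega\to E$ and large $m$, put
$$I_m[\mathcal D']=Cp^{2m|\lambda|}\sum_{\Omega/K_m}\mathcal D'\,\langle z^{-m}f_1,z^mf_2\rangle,$$
with $C$ as in (3.3). Then $I_m[1]=I_m$. We evaluate this sum in two ways.

First sum over $N_0/N_m$, which fixes $\mathcal D'$ and $z^{-m}f_1$. Then translate by $z^m$, and sum over $N_0/N_m$ again. This gives
$$I_m[\mathcal D']=C\bigl(f_1,\mathbf U^m(\mathcal D'\,\mathbf U^mf_2)\bigr).\tag{4.1}$$

Second, expand the $\Theta_i$ by the combinations of Fourier coefficients fixed in §3.5. For each $T$ that occurs, choose $x_T\in\mathbb V^{2n}$ with $Q(x_T)=T$. By Witt's theorem, $H(F)$ is transitive on such tuples. The stabilizer $H_T$ is the special orthogonal group of the plane $x_T^\perp$, that is, the norm one torus of the CM field of $\xi_T$. Hence
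$$I_m[\mathcal D']=\sum_T\ \sum_{h\in H_T(F)\backslash H(\mathbb A_f)/K^pK_m}\mathcal D'(h)\,a_m(T,h).\tag{4.2}$$
Here $a_m(T,h)$ is a polynomial in $T'$ as in §3.5, times the value at $h^{-1}x_T$ of the finite Schwartz function. Consequently:

- the $a_m(T,h)$ are uniformly bounded and left $H_T(\mathbb A_f)$-invariant;
- $\sum_ha_m(T,h)=a_m(T)$;
- $a_m(T,h)=0$ unless $p^mh_p^{-1}x_T\in\operatorname{supp}\varphi_p^{(m)}$.

## 5. Ordinary forms

We recall Hida theory for $MN$, in the formalism of [Em]. On $\mathcal C=C(\Omega/N_0,E)$, an element $g\in M$ with $gN_0g^{-1}\subset N_0$ acts by
$$U_gf(h)=\sum_{\nu\in N_0/gN_0g^{-1}}f(h\nu g).$$
The projector $e=\lim U_z^{k!}$ exists pointwise, and the action on $e\mathcal C$ extends to an isometric action of $M$. For a representation $W'$ of $M_0$, put $\mathcal S(W')=(e\mathcal C\,\hat\otimes\,W')^{M_0}$.

Let $W=U_N$ be the space of coinvariants; $A$ acts trivially on it. The limit $e=\lim\mathbf U^{k!}$ likewise exists on continuous $N_0M_0$-invariant functions $\Omega\to U$. Its image consists of $K_p$-invariant functions, because $\mathbf U$ lowers the level modulo each power of $p$. Projection to $W$ identifies this image with $\mathcal S(W)$, because $p^{|\lambda|}z$ is topologically nilpotent on $\ker(U\to W)$. By Casselman's canonical lifting,
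$$\mathcal S(W)=\bigoplus_\varsigma(\varsigma^{p,\infty})^{K^p}\otimes J_N(\varsigma_p)^{\mathrm{ord},M_0}.\tag{5.1}$$
The sum runs, with multiplicity, over automorphic representations of weight $U$. The superscript "ord" denotes the part where $\mathbf U$ has unit eigenvalues. The identification respects the Hecke algebra of $(M,M_0)$, up to a modulus twist trivial on $A$. The same holds for every algebraic weight.

Let $\mathcal S_\Pi\subset\mathcal S(W)$ be the $\mathbb T$-eigenspace of $\Pi\boxplus1$. It is a direct summand. Let $\mathcal H$ be the tensor product of the Hecke algebras of $(H(\mathbb A_f^p),K^p)$ and $(M,M_0)$.

**Lemma 5.1.** *The module $\mathcal S_\Pi$ is a sum of pairwise non-isomorphic absolutely simple $\mathcal H$-modules. The group $A$ acts trivially on it.*

*Proof.* Suppose $\varsigma$ contributes, and let $\tau'\otimes\vartheta$ be an irreducible quotient of $J_N(\varsigma_p)^{\rm ord}$. Then $\varsigma_p\subset\mathrm{Ind}(\tau'\otimes\vartheta)$. By (A), the semisimplified parameters satisfy
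$$\phi_{\tau'}\oplus\phi_\vartheta\oplus\phi_{\tau'}^\vee=D\oplus\eta\oplus1\oplus D^\vee .$$
Ordinarity says that $\phi_{\tau'}$ has the same total slope as $D$. This forces $\phi_{\tau'}=D$ up to semisimplification, and $\vartheta=1$.

By the geometric lemma, every other constituent of $J_N(\mathrm{Ind}(\tau'\otimes1))$ has strictly larger slope. So $J_N(\varsigma_p)^{\rm ord}=\tau'\otimes1$ is irreducible and determines $\varsigma_p$. Now use (5.1) and multiplicity one. ∎

Let $\nu_0=\mathrm N\circ\det$ on the factor $\mathrm{GL}_n$ of $M$. For each embedding $\sigma$ of $F$, let $\nu_\sigma$ generate the algebraic characters of the corresponding factor of $A$, with $\nu_\sigma=\sigma$ above $R$. For $y=(y_0,(y_\sigma))$ in a small polydisc, define a character of $M$ by
$$\Psi_y=\exp\Bigl(y_0\log_p\nu_0+\sum_\sigma y_\sigma\log_p\nu_\sigma\Bigr).$$
The group $M_0$ acts freely on $\Omega/N_0$, and $\Psi\equiv1\pmod p$. Hence $\mathcal S(W\otimes\Psi^{-1})$ is finite free over the polydisc and commutes with specialization.

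Let $f\neq0$ lie in a simple summand of $\mathcal S_\Pi$. By Lemma 5.1, the image of $\mathcal H$ in $\operatorname{End}\mathcal S(W)$ contains a projector onto $Ef$. The ring of germs of analytic functions at $y=0$ is henselian. So this projector lifts to a rank one idempotent in the algebra generated by $\mathcal H$ over that ring.

Since $\mathbb T$ and $A$ are central, we obtain an analytic family $\mathbf f(y)\in e\mathcal C\otimes W$ of $\mathbb T$-eigenforms, with $\mathbf f(0)=f$ and
$$g\,\mathbf f(y)=\Psi_y(g)\mathbf f(y)\quad(g\in M_0),\qquad a\,\mathbf f(y)=\delta_y(a)\mathbf f(y)\quad(a\in A).$$
The character $\delta_y$ is unitary and $\delta_0=1$. By continuity in $y$, it equals $\Psi_y$ on the maximal compact subgroup $A_c$ of $A$.

For $j\in E^R$, consider the formal line on which $y_\sigma=\varepsilon j_{\mathfrak p}$ for $\sigma$ above $\mathfrak p\in R$, and all other coordinates vanish. Along it,
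$$\delta_{y,\mathfrak p}=1+\varepsilon\,d_{\mathfrak p}(j)+O(\varepsilon^2),\qquad d_{\mathfrak p}(j)=j_{\mathfrak p}\ell_{\mathfrak p}+(\mathsf L_fj)_{\mathfrak p}\,o_{\mathfrak p}\qquad(\mathfrak p\in R).\tag{5.2}$$
This defines a matrix $\mathsf L_f$.

## 6. Galois cohomology classes

**Proposition 6.1.** *The matrix $\mathsf L_f$ is conjugate to an admissible matrix by a diagonal matrix of signs.*

*Proof.* **Step 1: the family.** Call $y$ *classical* if it is integral and $y_0\ge y_\sigma>0$ for all $\sigma$. These points are Zariski dense near $0$. At such a point, $\mathbf f(y)$ is a classical ordinary form. By (A) and (G), it has a semisimple self-dual Galois representation $\rho_y$, with Hodge–Tate weights $\pm(k_{\sigma,i}+y_0)$ and $\pm y_\sigma$. By [Ch, Prop. 7.1.1], the traces interpolate to a continuous analytic pseudocharacter $\mathbf t$, with $\mathbf t_0=\operatorname{tr}V+1$.

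The trace form of $V\oplus1$ has rank $(2n+1)^2+1$, and this rank cannot drop near $0$. So each nearby member of the family is irreducible, or is the sum of an irreducible representation and a self-dual character. For classical $y$ the second case is impossible, since no weight is zero. Thus $\rho_y$ is irreducible, its parameter is cuspidal, and it is orthogonal of determinant $\eta$.

**Step 2: local structure.** Fix $\mathfrak p\mid p$ and a classical $y$. By (A) and (G), the semisimplified Weil–Deligne representation of $\rho_y$ is $\phi_{\tau_y}\oplus\phi_{\vartheta_y}\oplus\phi_{\tau_y}^\vee$. Here $\tau_y\otimes\vartheta_y$ occurs in the ordinary Jacquet module, has $M_0$-fixed vectors, and $\vartheta_y=\delta_y\prod\nu_\sigma^{-y_\sigma}$.

Ordinarity makes the Newton and Hodge polygons meet at the vertex of abscissa $n$. By weak admissibility, there is a subrepresentation $\rho_y^+$ carrying the $n$ largest weights, with parameter $\phi_{\tau_y}$. The quotient $\rho_y^0=(\rho_y^+)^\perp/\rho_y^+$ is an orthogonal plane of determinant $\eta_{\mathfrak p}$, with weights $\pm y_\sigma$.

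If $\mathfrak p\in R$, this plane is the sum of a character $\vartheta_y\prod_\sigma\sigma^{\pm y_\sigma}$ and its inverse. Both that character and $\delta_y$ are unitary, and all $y_\sigma$ are positive. So all signs are $+$, and
$$\rho_y^0=\delta_{y,\mathfrak p}\oplus\delta_{y,\mathfrak p}^{-1}.$$

Since the level $M_0$ is fixed, there is an open subgroup $I'_{\mathfrak p}$ of inertia, independent of $y$, on which $\det\rho_y^+$ and the two characters of $\rho_y^0$ are algebraic. On $I'_{\mathfrak p}$, therefore, $\det\rho_y^+$ tends to $\det V_{\mathfrak p}^+$ as $y\to0$. Also, $\operatorname{tr}\rho_y^0$ on $I'_{\mathfrak p}$ is given by one of finitely many analytic expressions in $y$, according to the signs of the weights. Each expression equals $2$ when $y_\sigma=0$ for all $\sigma$ above $\mathfrak p$.

Choose $g_{\mathfrak p}\in I'_{\mathfrak p}$ such that $\det V^+_{\mathfrak p}(g_{\mathfrak p})$ is a simple eigenvalue on $\bigwedge^n(V\oplus1)$. This is possible: the condition is Zariski open, and it holds generically on the Hodge–Tate cocharacter, which lies in the Zariski closure of the image of $I'_{\mathfrak p}$ by Sen's theorem.

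The spectra of $g_{\mathfrak p}$ on the three graded pieces of $V\oplus1$ are then disjoint. Hensel's lemma gives corresponding projectors $P^+,P^0,P^-$, which are polynomials in $g_{\mathfrak p}$ with analytic coefficients. The convergence of determinants shows that $\rho_y^+=P^+\rho_y$ for classical $y$ near $0$. By Zariski density, the following hold throughout the family, for $g\in G_{\mathfrak p}$.

- (a) $\mathbf t(h(1-P)gP)=0$ for all $h\in G_F$ and $P\in\{P^+,\,P^++P^0\}$.
- (b) If $\mathfrak p\in R$, then $\mathbf t(P^0g)=\delta_{y,\mathfrak p}(g)+\delta_{y,\mathfrak p}(g)^{-1}$.
- (c) If $\mathfrak p\notin R$ and $g\in I'_{\mathfrak p}$, then $\mathbf t(P^0g)=2$ on the lines of (5.2).

**Step 3: a self-dual lattice.** Restrict to the line of some $j\ne0$. Let $\boldsymbol\rho$ be the semisimple representation with trace $\mathbf t$ over an algebraic closure of $E((\varepsilon))$. By (a), the images of $P^+$ and $P^++P^0$ are $G_{\mathfrak p}$-stable.

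If $\boldsymbol\rho$ were reducible, it would contain a self-dual character lifting $1$, hence the trivial character. This contradicts (b) at a prime with $j_{\mathfrak p}\ne0$. So $\boldsymbol\rho$ is irreducible. After enlarging $E$, it is defined over $E((\varepsilon))$ and has a stable lattice. It carries a nondegenerate invariant form, symmetric or alternating.

Take a stable lattice $\mathfrak L$ maximal subject to $\mathfrak L\subset\mathfrak L^\vee$. Then $\varepsilon\mathfrak L^\vee\subset\mathfrak L$. The quotients $\mathfrak L/\varepsilon\mathfrak L^\vee$ and $\mathfrak L^\vee/\mathfrak L$ carry nondegenerate invariant forms of the same type. Together their constituents are $V$ and $1$, each self-dual and occurring once. So each quotient is the orthogonal sum of its constituents. These have odd dimension, so the form is symmetric.

The space $\boldsymbol\rho$ is hyperbolic. Indeed, $P^+\boldsymbol\rho$ is isotropic, and by (b) the middle plane has an isotropic eigenline when $j_{\mathfrak p}\ne0$. Thus the discriminant has even valuation, and $\dim\mathfrak L^\vee/\mathfrak L$ is $0$ or $2n+2$. After rescaling the form, $\mathfrak L$ is self-dual and
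$$\mathfrak L/\varepsilon\mathfrak L=V\perp E\bar v,\qquad \bar v\text{ invariant}.$$

**Step 4: the class.** Lift $\bar v$ to $v\in\mathfrak L$ and put
$$c(g)=\varepsilon^{-1}(gv-v)\bmod\varepsilon.$$
This is a continuous cocycle. It takes values in $V$, because $gv$ and $v$ have the same norm. Its class does not depend on the lift. To study it at $\mathfrak p$, take $v\in P^0\mathfrak L$. Then $c(G_{\mathfrak p})\subset(V_{\mathfrak p}^+)^\perp$.

If $\mathfrak p\notin R$, then by (c) the group $I'_{\mathfrak p}$ acts on the middle orthogonal plane with trace $2$, hence trivially. So $c^0_{\mathfrak p}$ is unramified. It is zero because $\eta_{\mathfrak p}\ne1$.

If $\mathfrak p\in R$, the middle lattice has an isotropic basis $v_+,v_-$ on which $G_{\mathfrak p}$ acts by $\delta^{\pm1}_{y,\mathfrak p}$. Scale it so that $v=v_++v_-$. By (5.2),
$$c^0_{\mathfrak p}=d_{\mathfrak p}(j)\,(\bar v_+-\bar v_-).$$
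The norm of $\bar v_+-\bar v_-$ is minus that of $\bar v$, independently of $\mathfrak p$. After rescaling, we obtain $c\in\mathrm{Sel}$ with $c^0_{\mathfrak p}=\pm d_{\mathfrak p}(j)$ for every $\mathfrak p\in R$.

For each choice of signs, the $j$ for which such a class exists form a subspace of $E^R$. These finitely many subspaces cover $E^R$. So one choice works for all $j$, which proves the proposition. ∎

## 7. A function that detects both regulators

**Lemma 7.1.** *Let $\Delta=\langle a_1,\dots,a_r\rangle\simeq\mathbb Z^r$ act on a commutative $E$-algebra $\mathcal N$, and compatibly on an $\mathcal N$-module $\mathcal M$. For $1$-cocycles $\kappa_1,\dots,\kappa_r$ with values in $\mathcal N$, put*
$$\mathcal D=\sum_{\varpi\in S_r}\operatorname{sgn}(\varpi)\prod_{i=1}^r\bigl(a_{\varpi(1)}\cdots a_{\varpi(i-1)}\bigr)\kappa_i(a_{\varpi(i)}).$$
*Suppose $f\in\mathcal M^\Delta$, and each $\kappa_if$ is cohomologous to $l_if$ with $l_i\in\mathrm{Hom}(\Delta,E)$. Then $\mathcal Df=\det(l_i(a_j))f$ in the coinvariants $\mathcal M_\Delta$.*

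*Proof.* The ring $H^*(\Delta,\mathcal N)$ is graded commutative. So we can replace the factors one at a time, obtaining
$$\kappa_1\cup\dots\cup\kappa_r\cup f=l_1\cup\dots\cup l_r\cup f.$$
Evaluate on the fundamental cycle $\sum\operatorname{sgn}(\varpi)[a_{\varpi(1)}|\cdots|a_{\varpi(r)}]$. ∎

Let $\Delta\subset A$ be generated by uniformizers $a_{\mathfrak p}\in A_{\mathfrak p}$, $\mathfrak p\in R$. For $\mathfrak q\in R$, view $\ell_{\mathfrak q}$ as a homomorphism on $MN$ through $A_{\mathfrak q}$. Let $N'\subset N$ be a large compact open subgroup normalized by $M_0A_c$.

The profinite group $N'M_0A_c$ acts freely on $\Omega$, so the quotient map has a continuous section. Hence there are continuous functions $b_{\mathfrak q}:\Omega\to\mathbb Q_p$ with
$$b_{\mathfrak q}(hg)=b_{\mathfrak q}(h)+\ell_{\mathfrak q}(g)\qquad(g\in N'M_0A_c).$$
Define cocycles of $\Delta$ by
$$\kappa_{\mathfrak q}(a)(h)=b_{\mathfrak q}(ha)-b_{\mathfrak q}(h)-\ell_{\mathfrak q}(a).$$
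Let $\mathcal D$ be the function attached to them in Lemma 7.1. It is continuous, and it is $N_0M_0A_c$-invariant if $N'$ is large enough.

**Lemma 7.2.** *As $m\to\infty$ through factorials,*
$$I_m\to C(f_1,ef_2)\ne0,\qquad I_m^\flat\to C\bigl(f_1,e(\mathcal D\,ef_2)\bigr),$$
*with the same constant $C$.*

*Proof.* The first assertion follows from (4.1) and Lemma 3.2.

Suppose $h\in H(\mathbb A_f)$ satisfies $h_p^{-1}H_T(F_p)h_p=A$, and use this to identify the two tori. Let
$$\mathcal Y=H_T(F)\backslash H_T(\mathbb A_f)/K_T^pK_{T,p},$$
where $K_T^p=H_T(\mathbb A_f^p)\cap hK^ph^{-1}$ and $K_{T,p}$ is any compact open subgroup. This is a finite set. We claim that
$$\sum_{x\in\mathcal Y}\mathcal D(xh)=\mathcal R(\xi_T)\,\#\mathcal Y.\tag{7.1}$$

Define a matrix $\mathsf L^T$ by requiring that
$$d_{\mathfrak q}=\ell_{\mathfrak q}+\sum_{\mathfrak p\in R}\mathsf L^T_{\mathfrak p\mathfrak q}o_{\mathfrak p}$$
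vanish on the norm one $R$-units. Then $\det\mathsf L^T=\mathcal R(\xi_T)$. By finiteness of the class number, $d_{\mathfrak q}$ extends from $A$ to a continuous homomorphism $H_T(F)\backslash H_T(\mathbb A_f)\to\mathbb Q_p$.

The function $x\mapsto b_{\mathfrak q}(xh)-d_{\mathfrak q}(x)$ descends to $\mathcal Y$. Its coboundary is $\kappa_{\mathfrak q}-\sum_{\mathfrak p}\mathsf L^T_{\mathfrak p\mathfrak q}o_{\mathfrak p}$. Apply Lemma 7.1 to the algebra of functions on $\mathcal Y$, with $f=1$, and sum over $\mathcal Y$. This proves (7.1).

Now let $\mathcal D'$ be a locally constant $N_0M_0$-invariant approximation to $\mathcal D$. If $a_m(T,h)\ne0$, the span of $h_p^{-1}x_T$ is close to $X\oplus Y$, uniformly as $m\to\infty$. The orbit map of $H(F_p)$ on the Grassmannian is open at the nondegenerate subspace $X\oplus Y$. So for large $m$ there is $k\in H(F_p)$, small enough to fix $\mathcal D'$, such that $hk$ satisfies the hypothesis of (7.1).

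Decompose (4.2) into $H_T(\mathbb A_f)$-orbits. Each orbit is a set $\mathcal Y$ as above, on which $a_m(T,\cdot)$ is constant. By (7.1) and the ultrametric inequality,
$$\bigl|I_m[\mathcal D']-I^\flat_m\bigr|\le\sup|a_m(T,h)|\cdot\|\mathcal D'-\mathcal D\|\qquad(m\gg0).$$
By (4.1), $I_m[\mathcal D']\to C(f_1,e(\mathcal D'ef_2))$. Let $\mathcal D'$ tend to $\mathcal D$. ∎

**Lemma 7.3.** *For $f$ in a simple summand of $\mathcal S_\Pi$, the $\mathcal S_\Pi$-component of $e(\mathcal Df)$ is $\det(\mathsf L_f)f$.*

*Proof.* Let $\mathcal N$ be the algebra of continuous functions on $\Omega$ invariant under $M_0$ and under some $N_k$. Put
$$\widetilde{\mathcal M}=\varprojlim_kC(\Omega/N_k,W),$$
where the transition maps sum over $N_k/N_{k+1}$. This is an $\mathcal N$-module. The group $M_0A$ acts on it compatibly, by translation and through $W$.

With $z$ acting by translation only, define
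$$i:e\mathcal C\otimes W\to\widetilde{\mathcal M},\quad i(f')=(z^kU_z^{-k}f')_k,\qquad \operatorname{pr}\bigl((f'_k)_k\bigr)=ef'_0.$$
If $g\in M$ is central and contracts $N_0$, the zeroth component of $g\cdot(f_k')$ is $U_gf'_0$. It follows that both maps are $M_0A$-equivariant. Also $\operatorname{pr}\circ\, i=\mathrm{id}$ and $\operatorname{pr}(\mathcal D\,i(f))=e(\mathcal Df)$.

Let $f_{\mathfrak q}$ be the derivative of $\mathbf f$ along the line of the $\mathfrak q$-th basis vector of $E^R$. Put $l_{\mathfrak q}=\sum_{\mathfrak p}(\mathsf L_f)_{\mathfrak p\mathfrak q}o_{\mathfrak p}$. By §5,
$$(g-1)f_{\mathfrak q}=\ell_{\mathfrak q}(g)f\quad(g\in M_0),\qquad(a-1)f_{\mathfrak q}=(\ell_{\mathfrak q}+l_{\mathfrak q})(a)f\quad(a\in\Delta).$$
Hence $b_{\mathfrak q}\,i(f)-i(f_{\mathfrak q})$ lies in $\mathcal M=\widetilde{\mathcal M}^{M_0}$, and its coboundary is $(\kappa_{\mathfrak q}-l_{\mathfrak q})\,i(f)$. Lemma 7.1 gives
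$$\mathcal D\,i(f)=\det(\mathsf L_f)\,i(f)\quad\text{in }\mathcal M_\Delta.$$
Apply $\operatorname{pr}$ and project to $\mathcal S_\Pi$, on which $\Delta$ acts trivially. ∎

## 8. Proofs of the main results

### 8.1. Theorem A under $(*)$

Parts (1) and (2) follow from Proposition 3.3. For (3), Proposition 6.1 gives $\det\mathsf L_f=\mathcal L(V)$ for every $f$ in a simple summand of $\mathcal S_\Pi$. By Lemma 7.3 and linearity, the $\mathcal S_\Pi$-component of $e(\mathcal D\,ef_2)$ is $\mathcal L(V)\,ef_2$.

The functional $(f_1,\cdot)$ is a $\mathbb T$-eigenfunctional, and it is nonzero on $ef_2\in\mathcal S_\Pi$. So it factors through the projection to $\mathcal S_\Pi$. Lemma 7.2 now gives
$$\lim I_m^\flat/I_m=\mathcal L(V),$$
and Proposition 3.3 proves (3). The Selmer hypothesis was used only to know that all admissible matrices have the same determinant.

### 8.2. The remaining case

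Suppose $\eta=1$ and $d$ is odd. Choose a totally real quadratic extension $F'/F$ in which every $\mathfrak p\mid p$ is inert, and let $\eta'$ be its character. Since $2n+1$ is odd, the base change $\Pi'$ is cuspidal and $V|_{G_{F'}}$ is absolutely irreducible. Both $\Pi'$ and $\Pi\otimes\eta'$ satisfy our hypotheses and $(*)$. The latter has no exceptional primes.

By inductivity of local factors, there is a constant $C_0\ne0$ such that
$$L^{\rm mod}_{\Pi'}=C_0\,L^{\rm mod}_\Pi L^{\rm mod}_{\Pi\otimes\eta'},\qquad\mathcal E^+_{\Pi'}=2^{-r}C_0\,\mathcal E^+_\Pi\,\mathcal E^+_{\Pi\otimes\eta'}.$$
By Proposition 3.3, $\mathbf L_{\Pi\otimes\eta'}$ is a unit of $\Lambda_0$, with value $\mathcal E^+_{\Pi\otimes\eta'}$ at the trivial character. So $\mathbf L_\Pi=\mathbf L_{\Pi'}/(C_0\mathbf L_{\Pi\otimes\eta'})$ satisfies (1) and (2).

Assume $H^1_f(F,V)=0$, and let $\mathsf L'$ be admissible over $F'$. Averaging the corresponding classes over $\mathrm{Gal}(F'/F)$ does not change their local components $c^0_{\mathfrak P}$. The averaged classes descend to $F$. Restriction sends $\ell_{\mathfrak p}$ to $\ell_{\mathfrak P}$ and $o_{\mathfrak p}$ to $2o_{\mathfrak P}$. Hence $\mathsf L'/2$ is admissible over $F$.

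Every admissible matrix over $F'$ therefore has determinant $2^r\mathcal L(V)$. Apply §8.1 to $\Pi'$ and divide by $C_0\mathbf L_{\Pi\otimes\eta'}$. This proves (3). ∎

### 8.3. Corollary B

By Newton–Thorne [NT], $V$ comes from a cuspidal $\Pi$. The Zariski closure of the image of $\rho$ contains $\mathrm{SL}_2$, which gives (Irr). Near ordinarity gives (Pan).

Thorne [Th] proves that $H^1_f(K^+,\operatorname{ad}\varrho)=0$ when $\varrho$ is attached to a polarizable, regular algebraic, cuspidal representation over a CM field $K$, and is irreducible over $K(\mu_{p^\infty})$. Let $K^+/F$ be totally real of degree at most two, and let $K/K^+$ be a CM extension with character $\eta_K$. The theorem applies to $\varrho=\mathrm{Sym}^n\rho|_{G_K}$, for which
$$\operatorname{ad}\varrho=\bigoplus_{i=0}^n\mathrm{Sym}^{2i}\rho\otimes(\det\rho)^{-i}\otimes\eta_K^{\,i+1}.$$
For even $n$, take $K^+=F$ and $\eta_K=\eta$. For odd $n$, take $K^+$ to be the field cut out by $\eta$, and any $K$. In both cases $H^1_f(F,V)=0$, so Theorem A applies.

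In the multiplicative case, $(V_{\mathfrak p}^+)^\perp$ has as a quotient the extension of $E$ by $E(1)$ given by the Tate period $q_{\mathfrak p}$. So $c_{\mathfrak p}^0(q_{\mathfrak p})=0$ for $c\in\mathrm{Sel}$, and
$$\mathcal L(V)=\prod_{\mathfrak p\in R}\Bigl(-\frac{\log_pq_{\mathfrak p}}{\operatorname{ord}_pq_{\mathfrak p}}\Bigr).$$
This is nonzero, because each $q_{\mathfrak p}$ is transcendental [BDGP]. ∎
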